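\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}
\usepackage{hyperref}
\let\eps\varepsilon
\let\phi\varphi
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{A dichotomy of metric measure spaces via universal differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the complete doubling spaces with a Poincar\'e inequality in which Cheeger's differentiability theorem is sharp for real-valued functions. They are exactly the spaces covered, up to a null set, by countably many Lipschitz curves. Every other such space contains a compact null set in which each Lipschitz function has a point of differentiability. Sets of this kind also exist for mappings into $\R^m$, in every chart of dimension greater than $m$ and in every unrectifiable chart of dimension one.
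\end{abstract}

\section{Introduction}

On the real line, Lebesgue's differentiability theorem cannot be improved: by Zahorski~\cite{Z}, each null set is contained in the non-differentiability set of a Lipschitz function. Preiss~\cite{P} discovered that the plane behaves differently. It has null subsets containing a point of differentiability of every real-valued Lipschitz function; a set with this property is called a \emph{universal differentiability set} (UDS). Dor\'e and Maleva~\cite{DoM} found compact null examples, and Dymond and Maleva~\cite{DM16} found examples of Minkowski dimension one. Preiss and Speight~\cite{PSp} constructed null sets in $\R^k$ which serve all Lipschitz mappings into $\R^m$, whenever $m<k$.

Dymond and Maleva~\cite{DM} then considered a typical Lipschitz function in place of every Lipschitz function, and obtained a dichotomy of analytic subsets of $\R^k$ which is governed by curves. They pointed to non-Euclidean spaces as the next setting for this theory. There, however, even the existence of null UDS has been established only in particular examples. Cheeger~\cite{Ch} proved that Lipschitz functions are differentiable almost everywhere in every complete doubling space with a Poincar\'e inequality, or \emph{PI space}. Which PI spaces behave like the line, and which like the plane?

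Null UDS have been constructed in Heisenberg groups~\cite{PS1}, in Carnot groups of step two~\cite{LPS} and in some groups of higher step~\cite{PS2}. These proofs follow Preiss in deducing differentiability from the maximality of a directional derivative, an implication which can fail in the Engel group~\cite{LPS}. Eriksson-Bique, Pinamonti and Speight~\cite{EPS} treated Laakso space by a different method, using explicit mutually singular measures; see also Schioppa~\cite{S}.

In the present paper we answer the question for all PI spaces. Zahorski's theorem survives only in spaces which are, up to a null set, countable unions of curves. All the others contain a compact null UDS. We also prove the theorem of Preiss and Speight, with a compact set, in every PI space. The precise statements are Theorems~\ref{thm:main} and~\ref{thm:rect} and Corollary~\ref{cor:dich}.

We now fix the terminology. We write $\Lip(f)$ for the Lipschitz constant of $f$, and $\Lip_x(f)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$. Balls are open, and matrices carry the Euclidean norm and scalar product. A PI space is a complete metric space $(X,d)$ with more than one point, equipped with a doubling Borel measure $\mu$, for which there are $p,\lambda,C\ge1$ such that
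\[
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le Cr\Bigl(\frac1{\mu(\lambda B)}\int_{\lambda B}\Lip_x(f)^p\,d\mu(x)\Bigr)^{1/p}
\]
for all Lipschitz $f\colon X\to\R$ and all balls $B$ of radius $r$. Here $f_B$ is the mean of $f$ over $B$. Throughout the paper $X$ is a PI space.

\begin{defn}
Let $\phi\colon X\to\R^k$ be Lipschitz, $k\ge1$. A mapping $f\colon X\to\R^m$ is \emph{differentiable} at $x$ with respect to $\phi$ if there is a unique $Df(x)\in\R^{m\times k}$ such that
\[
f(y)=f(x)+Df(x)(\phi(y)-\phi(x))+o(d(x,y)).
\]
A \emph{$k$-dimensional chart} is a pair $(U,\phi)$, with $U$ Borel, such that every Lipschitz function is differentiable at almost every point of $U$. An \emph{atlas} is a countable family of disjoint charts covering almost all of $X$.
\end{defn}

Cheeger's theorem asserts that $X$ has an atlas. Once an atlas is fixed, a point of differentiability means a point of one of its charts at which the mapping is differentiable with respect to that chart. Note that a Borel subset of a chart is again a chart.

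\begin{defn}
A \emph{curve fragment} is a Lipschitz image of a compact subset of $\R$. We call $X$ \emph{rectifiable} if countably many curve fragments cover almost all of $X$. A Borel set is \emph{purely $\mu$-unrectifiable} if it meets every curve fragment in a $\mu$-null set.
\end{defn}

\section{Main Results}
\subsection{Statement of main results}

\begin{theorem}\label{thm:main}
Let $(U,\phi)$ be a $k$-dimensional chart of positive measure in a PI space $X$, and let $m\ge1$. Suppose that either
\begin{enumerate}[(a)]
\item $m<k$, or
\item $k=1$ and $U$ is purely $\mu$-unrectifiable.
\end{enumerate}
Then there is a compact set $E\subseteq U$ with $\mu(E)=0$ such that every Lipschitz mapping $X\to\R^m$ is differentiable at some point of $E$.
\end{theorem}

The counterpart of Theorem~\ref{thm:main} is a simple consequence of Zahorski's theorem.

\begin{theorem}\label{thm:rect}
Let $X$ be a rectifiable PI space with a fixed atlas. There is a set $X_0$ of full measure such that, for every null set $N\subseteq X_0$, some Lipschitz function $X\to\R$ is differentiable at no point of $N$.
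\end{theorem}

An atlas is only meaningful up to null sets, which is the reason for passing to $X_0$. If $X$ is not rectifiable, then removing a countable union of curve fragments of maximal measure from a large ball leaves a purely $\mu$-unrectifiable set of positive measure. Theorem~\ref{thm:main} with $m=1$ applies to any chart of positive measure inside that set. We arrive at the following dichotomy.

\begin{cor}\label{cor:dich}
For a PI space $X$ with a fixed atlas, exactly one of the following holds.
\begin{enumerate}[(i)]
\item $X$ is rectifiable, and there is a set of full measure whose universal differentiability subsets are precisely its subsets of positive outer measure.
\item $X$ is not rectifiable, and every set of full measure contains a compact null universal differentiability set.
\end{enumerate}
\end{cor}

\begin{remark}
No group structure, self-similarity or regularity of the distance is assumed. Thus the results cover, for example, compact $\mathrm{RCD}(K,N)$ spaces with $N<\infty$, compact sub-Riemannian manifolds and the Bourdon--Pajot spaces.

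We obtain no bound on the Hausdorff dimension of $E$, and we do not treat the range $m\ge k\ge2$. No general existence theorem can be expected in that range, in view of the result for mappings $\R^2\to\R^2$ presented in~\cite{ACP}.
\end{remark}

\subsection{Strategy of the proof of universal differentiability}

Fix a chart $(U,\phi)$ with $\mu(U)>0$ and, after scaling, $\Lip(\phi)\le1$. Uniqueness of the derivative at $x$ means that $a\mapsto\Lip_x(\sk a\phi)$ is a norm on $\R^k$. By inner regularity we can therefore choose a non-empty, totally disconnected compact set $K\subseteq U$ and $C_0\ge1$ such that every non-empty relatively open subset of $K$ has positive measure and $\Lip_x(\sk a\phi)\ge|a|/C_0$ for all $x\in K$ and $a\in\R^k$. In particular,
\[
|Dg|\le C_0\Lip(g)\quad\text{a.e.\ on $K$, for every Lipschitz }g\colon X\to\R.
\]
We normalise $\mu$ so that $\mu(K)=1$.

We use three known facts.
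\begin{enumerate}[(F1)]
\item If $g_n\to g$ locally uniformly and $\sup_n\Lip(g_n)<\infty$, then $Dg_n\to Dg$ weakly$^*$ in $L^\infty(K)$. This follows from the closability of the differential~\cite[Theorem~4.47]{Ch} and Mazur's lemma.
\item The set $U$ is a countable union of Borel sets $U'$ for which $\mu|_{U'}=\int\mu_\gamma\,d\mathbb P(\gamma)$. Here $\mathbb P$ is a probability measure on bilipschitz maps $\gamma$ from compact subsets of $\R$ into $X$ with $(\phi\circ\gamma)'\neq0$ almost everywhere, and $\mu_\gamma$ is absolutely continuous with respect to $\mathcal H^1$ on the image of $\gamma$. This is part of Bate's theorem~\cite[Theorem~6.6]{B}.
\item If $\{x_i\}$ is a maximal $r$-separated subset of $X$, there is a partition of unity $\{\theta_i\}$ with $\theta_i$ supported in $B(x_i,2r)$ and $\Lip(\theta_i)\le C/r$. Each support meets at most $C$ others, and $C$ depends only on the doubling constant.
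\end{enumerate}

The proof is organised around the following property of $K$.

\begin{defn}\label{def:narrow}
We say that $K$ is \emph{$m$-narrow} if for every $\Lambda\in\R^{m\times k}$, every relatively clopen $Q\subseteq K$ and every $\eps>0$ there is a Borel function $\sigma$ with $|\sigma|\le\one_Q$ such that
\[
\int\sigma^2\,d\mu\ge\frac{\mu(Q)}4,\qquad\Bigl|\int\sigma\,d\mu\Bigr|\le\eps,\qquad\Bigl|\int\sigma\sk{Df}\Lambda\,d\mu\Bigr|\le\eps
\]
for all $1$-Lipschitz $f\colon X\to\R^m$.
\end{defn}

In a narrow set we can redistribute a definite proportion of the measure while hardly changing the mean of one component of the derivative, for all Lipschitz mappings at once. The name is borrowed from the theory of narrow operators~\cite{PR}. Theorem~\ref{thm:main} follows immediately from the next three statements, which are proved in Sections~\ref{sec:select}, \ref{sec:high} and~\ref{sec:curve} respectively.

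\begin{theorem}\label{thm:select}
If $K$ is $m$-narrow, then some compact null set $E\subseteq K$ contains a point of differentiability of every Lipschitz mapping $X\to\R^m$.
\end{theorem}

\begin{prp}\label{prp:high}
If $m<k$, then $K$ is $m$-narrow.
\end{prp}

\begin{theorem}\label{thm:curve}
If $k=1$ and $K$ is purely $\mu$-unrectifiable, then $K$ is $m$-narrow for every $m$.
\end{theorem}

For Theorem~\ref{thm:select} we maximise a functional to which smaller and smaller penalties are added. This scheme goes back to Preiss~\cite{P} and Borwein and Preiss~\cite{BP}, and is central to~\cite{LPT,PSp}. We apply it to conditional expectations of $Df$ rather than to directional derivatives. Maximality is tested against product measures, which are singular by Kakutani's argument~\cite{Ka}; explicit singular measures play a related role in~\cite{S,EPS}. For Theorem~\ref{thm:curve} we show that the failure of narrowness detects a curve of positive measure.

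\section{Differentiability inside narrow sets}\label{sec:select}

This section contains the proof of Theorem~\ref{thm:select}.

\paragraph{Notation.} Let $\LL$ be the set of $f\colon X\to\R^m$ with $\Lip(f)\le1/(C_0\sqrt m)$. It suffices to treat $f\in\LL$, and then $|Df|\le1$ almost everywhere on $K$. For $A\in\R^{m\times k}$ put
\[
\dev(f,A;y,r)=\frac1r\sup_{z\in B(y,r)}|f(z)-f(y)-A(\phi(z)-\phi(y))|.
\]
A \emph{partition} is a finite partition into non-empty relatively clopen subsets of $K$, which are called \emph{cells}.

\begin{lemma}\label{lem:flat}
For each $\eps\in(0,1)$ there are $s,C>0$ with the following property. Let $Q\subseteq K$ be relatively clopen, let $\eta>0$, and let $\rho>0$ be sufficiently small. If $0<\rho'<\rho$ and $\PP$ is a partition of $Q$ of sufficiently small mesh, then for all $f\in\LL$ and $|A|\le1$,
\[
\mu(B)\le C\mu\{y\in Q\colon|\E[Df|\PP](y)-A|>s\}+\eta.
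\]
Here $B$ is the union of the cells containing a point $y$ with $\dev(f,A;y,r)>\eps$ for some $r\in[\rho',\rho]$.
\end{lemma}

\begin{proof}
Given $f$ and $A$, let $g=f-A\phi$, so that $\Lip(g)\le2$. Let $Y$ be the set of $y\in Q$ for which there are $r\le\rho$ and $z\in B(y,2r)$ with $|g(z)-g(y)|>\eps r/2$. For such $y$ and $r$, doubling shows that the mean oscillation of $g$ on $B(y,3r)$ is at least a constant multiple of $r$, with a constant depending on $\eps$. By the Poincar\'e inequality, the mean of $\Lip_x(g)^p$ over $B(y,3\lambda r)$ is at least some $c=c(\eps)>0$.

Choose $s$ with $(2s)^p\le c/2$. Since $\Lip_x(g)\le|Df(x)-A|$ almost everywhere on $Q$, the set
\[
\{x\in Q\colon|Df(x)-A|>2s\}\cup\{x\colon0<d(x,Q)\le3\lambda\rho\}
\]
occupies at least the proportion $2^{-p-1}c$ of this ball. The measure of the second set in the union tends to zero with $\rho$. For small $\rho$, the weak type inequality for the maximal function therefore gives
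\begin{equation}\label{eq:weak}
\mu(Y)\le C'\int_Q(|Df-A|-s)_+\,d\mu+\eta/2,\qquad C'=C'(\eps).
\end{equation}

Suppose that the lemma fails with $C=2C'$ for a sequence $(f_n,A_n,\PP_n)$ with mesh tending to zero, and let $B_n$ be the corresponding sets. After adding constants and passing to a subsequence, $f_n\to f$ locally uniformly and $A_n\to A$. As $\rho'>0$, for large $n$ the set $B_n$ is contained in the set $Y$ associated with $f$ and $A$. By (F1), $\E[Df_n|\PP_n]\to Df$ weakly$^*$ on $Q$. By convexity, the integral in~\eqref{eq:weak} is thus at most
\[
\liminf_n\int_Q(|\E[Df_n|\PP_n]-A_n|-s)_+\,d\mu\le2\liminf_n\mu\{|\E[Df_n|\PP_n]-A_n|>s\}.
\]
This contradicts the choice of the sequence.
\end{proof}

For $i\ge1$ let $s_i$ and $C_i$ be the constants of Lemma~\ref{lem:flat} for $\eps=2^{-i}$. We may assume that $s_{i+1}\le s_i\le2^{-i}$.

\paragraph{Construction of the set.}
Divide the positive integers into consecutive finite intervals $(N_{e-1},N_e]$, $e\ge1$, called \emph{epochs}. The $e$-th epoch is in turn divided into intervals called \emph{blocks}, one for each element of a finite $2^{-e}$-net $\mathcal N_e$ of $\{\Lambda\in\R^{m\times k}\colon|\Lambda|\le3\}$. We write $\Lambda^I$ for the matrix attached to the block $I$. The blocks of the $e$-th epoch have a common length $b_e$, chosen so that
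\[
(\#\mathcal N_e)(1-\tfrac1{512})^{b_e}\le2^{-e}.
\]

We construct successively finer partitions $\PP_0=\{K\},\PP_1,\dots$ of $K$ with mesh tending to zero, radii $\rho_n\downarrow0$, and $\PP_n$-measurable functions $\sigma_n\colon K\to[-1,1]$. Write $\E_n$ for the conditional expectation given $\PP_n$. For $f\in\LL$ let $F_n=\E_nDf$, and let $B^i_n$ be the union of those cells of $\PP_{n+2}$ which contain a point $y$ with
\[
\dev(f,F_n(y);y,r)>2^{-i}\quad\text{for some }r\in[\rho_{n+1},\rho_n].
\]
We require the following for every $f\in\LL$.
\begin{enumerate}[(A)]
\item $\E_{n-1}\sigma_n=0$ and $\E_{n-1}\sigma_n^2\ge1/8$.
\item $|\E_{n-1}(\sigma_n\sk{Df}{\Lambda^I})|\le2^{-n}$, where $I$ is the block containing $n$.
\item $\E_n\one_{B_n^i}\le C_i\,\E_n\one_{\{|F_{n+2}-F_n|>s_i\}}+2^{-n}$ for $1\le i\le n$.
\end{enumerate}
Given $\PP_n$, choose $\rho_n$ small enough for Lemma~\ref{lem:flat} to apply to each $Q\in\PP_n$, with $\eta=2^{-n}\mu(Q)$ and $\eps=2^{-i}$, $i\le n$. Next take on each cell of $\PP_n$ a function given by Definition~\ref{def:narrow}, with very small $\eps$. Approximate it in $L^1$ by a locally constant function, subtract the mean and rescale slightly. This defines $\sigma_{n+1}$ satisfying (A) and (B). Finally choose $\PP_{n+1}$ so fine that $\sigma_{n+1}$ is constant on its cells and, if $n\ge1$, that Lemma~\ref{lem:flat} applies on each cell of $\PP_{n-1}$ with $\rho'=\rho_n$ and $\rho=\rho_{n-1}$. This gives (C) for $n-1$. None of these choices depends on $f$.

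Set $w_n=1+\sigma_n/2$ and $W_I=\prod_{n\in I}w_n$. Let $G_e$ be the union of the sets $\{W_I\ge1\}$ over the blocks $I$ of the $e$-th epoch, and define
\[
E=\Bigl\{y\in K\colon\sum_{e\colon y\notin G_e}\frac1e\le1\Bigr\}.
\]
The sets $G_e$ are relatively clopen, so $E$ is compact. Since $\sqrt{1+t}\le1+t/2-t^2/16$ for $|t|\le1/2$, property (A) gives $\E_{n-1}\sqrt{w_n}\le1-\frac1{512}$. Hence each block $I=(a,b]$ of the $e$-th epoch satisfies
\begin{equation}\label{eq:hell}
\E_a\one_{\{W_I\ge1\}}+\E_a\bigl(W_I\one_{\{W_I<1\}}\bigr)\le\E_a\sqrt{W_I}\le2^{-e}/\#\mathcal N_e.
\end{equation}
In particular $\mu(G_e)\le2^{-e}$. Every point of $E$ lies in infinitely many $G_e$, so $\mu(E)=0$. Note also that $\bigcap_eG_e\ne\emptyset$, because every cell of $\PP_{n-1}$ contains a cell of $\PP_n$ on which $w_n\ge1$.

\paragraph{The penalised functionals.}
Fix $f\in\LL$. We shall choose integers $0=\ell_0<\ell_1<\dots$, nested cells $Q_j\in\PP_{\ell_j}$ with $Q_0=K$, and matrices $L_1,L_2,\dots$ of norm at most one. These determine the $\PP_n$-measurable penalties
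\begin{align*}
Z^0_n&=\sum_{e\colon N_e\le n}\frac1e\one_{K\setminus G_e},\\
Z^i_n&=\one_{\{\max_{\ell_i\le l\le n}|F_l-L_i|>s_i\}}+\sum_{l=\ell_i}^{n-2}\one_{B_l^i}+2\,\E_n\one_{B^i_{n-1}}\qquad(i\ge1,\ n>\ell_i).
\end{align*}
Put $t_0=2$, and for $i\ge1$ put $M_i=(4+240C_i)/s_i^2$ and $t_i=2^{-i-2}/M_i$. For $n>\ell_j$ define
\[
\Theta^j_n=q_j(F_n)-\sum_{i=0}^jt_iZ_n^i,\qquad\text{where}\quad q_j(L)=|L|^2-\sum_{i=1}^jt_i|L-L_i|^2,
\]
and let $\alpha_j=\limsup_{n\to\infty}\max_{Q_j}\Theta_n^j$. Clearly $\Theta_n^j\le1$. The induction hypothesis is as follows.
\begin{enumerate}
\item[$(\mathrm H_j)$] The number $\alpha_j$ is finite. There is $\eta_j>0$ such that, for all large $n$, at every point of $Q_j$ where $\Theta^j_n>\alpha_j-\eta_j$ we have $Z_n^i<1$ for $0\le i\le j$ and $|F_n-L_i|\le s_i/2$ for $1\le i\le j$.
\end{enumerate}
As $\bigcap_eG_e\neq\emptyset$, we have $\alpha_0\ge0$, and $(\mathrm H_0)$ holds with $\eta_0=1$. The main step shows that the next penalty can be added at almost no cost.

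\begin{lemma}\label{lem:step}
Assume $(\mathrm H_j)$ and let $\zeta>0$. Then $\ell_{j+1}$, $Q_{j+1}$ and $L_{j+1}$ can be chosen so that $\alpha_{j+1}\ge\alpha_j-\zeta$.
\end{lemma}

\begin{proof}
Let $Q\in\PP_\ell$ run through a sequence of cells inside $Q_j$ such that $\ell\to\infty$ and the value of $\Theta_\ell^j$ on $Q$ tends to $\alpha_j$. Let $A$ be the value of $F_\ell$ on $Q$. We show that $\ell_{j+1}=\ell$, $Q_{j+1}=Q$ and $L_{j+1}=A$ will do once $\ell$ is large. With this choice, $(\mathrm H_j)$ gives $|A-L_i|\le s_i/2$ for $1\le i\le j+1$.

Let $\Lambda=\nabla q_j(A)$. Since $\sum_{i\ge1}t_i\le1/4$, we have $|\Lambda|\le3$ and
\begin{equation}\label{eq:convex}
q_j(L)\ge q_{j+1}(L)\ge q_j(A)+\sk{L-A}\Lambda+\tfrac34|L-A|^2\quad\text{for all }L.
\end{equation}
In each epoch $e$ with $N_{e-1}\ge\ell$ select a block $I$ with $|\Lambda^I-\Lambda|\le2^{-e}$, and let $\mathcal I$ be the union of the selected blocks. Fix an integer $T>\ell$. On $Q$, let $\tau$ be the first $n>\ell$ such that $|F_n-A|>s_{j+1}/2$ or $n=T$. By (A),
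\[
\nu=\Bigl(\prod_{n\in\mathcal I,\ n\le\tau}w_n\Bigr)\frac{\mu|_Q}{\mu(Q)}
\]
is a probability measure. Since $\frac12\le w_n\le\frac32$, for $n\ge\ell$ and every $\PP_{n+p}$-measurable $Y\ge0$ we have
\begin{equation}\label{eq:compare}
(\tfrac12)^p\,\E_nY\le\E_\nu[Y|\PP_n]\le(\tfrac32)^p\,\E_nY\quad\text{on }Q.
\end{equation}
On each cell of $\PP_n$ where $\tau=n$, the measure $\nu$ is a multiple of $\mu$. Thus $(F_{\tau+h})_{h\ge0}$ is a $\nu$-martingale. Put
\[
V_h=\E_\nu|F_{\tau+h}-A|^2\le4.
\]
Below, $o(1)$ tends to zero as $\ell\to\infty$, for fixed $h$ and uniformly in $T$. We claim that
\begin{align}
\E_\nu\sk{F_{\tau+h}-A}\Lambda&=o(1),\label{eq:drift}\\
\E_\nu Z^0_{\tau+h}&\le Z^0_\ell+o(1),\label{eq:z0}\\
\E_\nu Z^i_{\tau+h}&\le Z^i_\ell+M_iV_{h+1}+o(1)\qquad(1\le i\le j+1),\label{eq:zi}
\end{align}
where $Z_\ell^i$ is evaluated on $Q$ and $Z^{j+1}_\ell$ means $0$.

In~\eqref{eq:drift}, only the increments $F_n-F_{n-1}$ with $n\in\mathcal I$ and $n\le\tau$ contribute to the expectation. Over a selected block $I=(a,b]$ of the $e$-th epoch they add up to $F_{b\wedge\tau}-F_{a\wedge\tau}$, which has norm at most $2$. Replacing $\Lambda$ by $\Lambda^I$ on this block therefore costs at most $2^{1-e}$. After the replacement, the $n$-th increment contributes at most $2^{-n}$ in absolute value, by (A) and (B). Summation gives~\eqref{eq:drift}.

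For~\eqref{eq:z0}, consider the epochs ending in $(\ell,\tau+h]$. At most $h+1$ of them are not contained in $(\ell,\tau]$, and these add $o(1)$ to $Z^0$. For an epoch $e$ with selected block $I=(a,b]$, inequality~\eqref{eq:hell} gives
\[
\nu(\{\tau\ge N_e\}\setminus G_e)\le\nu\{\tau\ge b,\ W_I<1\}\le2^{-e}.
\]
Summing over $e$ proves~\eqref{eq:z0}.

For~\eqref{eq:zi}, let $Y_i$ be the event that $|F_{\tau+h'}-A|>s_i/2$ for some $0\le h'\le h+1$. By Doob's inequality, $\nu(Y_i)\le4V_{h+1}/s_i^2$. We have $|F_n-A|\le s_i/2$ for $\ell\le n<\tau$, so between times $\ell$ and $\tau+h$ the first term of $Z^i$ grows by at most $\one_{Y_i}$. If $i\le j$, the new term $\one_{B^i_{\ell-1}}$ has $\nu$-expectation at most the last term of $Z^i_\ell$, by~\eqref{eq:compare}. All the remaining new terms are bounded by
\[
\sum_{n\ge\ell}\one_{\{n<\tau+h\}}\bigl(\one_{B^i_n}+2\,\E_{n+1}\one_{B^i_n}\bigr).
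\]
The event $\{n<\tau+h\}$ is $\PP_n$-measurable. By~\eqref{eq:compare} and (C), the $\nu$-expectation of this sum is at most $24C_i\,\E_\nu H+o(1)$, where $H$ is the number of $n\in[\ell,\tau+h)$ with $|F_{n+2}-F_n|>s_i$. No $n<\tau-2$ is counted, and $\tau-2$ and $\tau-1$ can be counted only on $Y_i$. By the orthogonality of martingale increments,
\[
\E_\nu H\le2\nu(Y_i)+s_i^{-2}\sum_{h'=0}^{h-1}\E_\nu|F_{\tau+h'+2}-F_{\tau+h'}|^2\le10\,V_{h+1}/s_i^2.
\]
This proves~\eqref{eq:zi}.

We now use maximality. By the definition of $\alpha_j$ and the choice of $Q$, we have $\Theta^j_{\tau+h}\le\Theta_\ell^j+o(1)$ everywhere on $Q$. Integrate this with respect to $\nu$, and apply~\eqref{eq:convex}, \eqref{eq:drift}--\eqref{eq:zi} and $\sum_{i\ge1}t_iM_i\le1/4$. The result is
\[
\tfrac34V_h\le\tfrac14V_{h+1}+o(1).
\]
Iterating, $V_1\le4\cdot3^{-h}+o(1)$ for every $h$. Hence $V_0\le V_1=o(1)$, and so $\nu\{\tau<T\}=o(1)$.

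The same estimates with $h=0$ now give $\E_\nu\Theta^{j+1}_\tau\ge\alpha_j-o(1)$. Since $\Theta^{j+1}_\tau\le1$ and $\nu\{\tau=T\}=1-o(1)$, it follows that $\max_Q\Theta_T^{j+1}\ge\alpha_j-o(1)$. This is uniform in $T$, so $\alpha_{j+1}\ge\alpha_j-\zeta$ when $\ell$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Given $(\mathrm H_j)$, apply Lemma~\ref{lem:step} with $3\zeta=\min(\eta_j,t_{j+1}s_{j+1}^2/4)$. Let $n$ be large, and consider a point of $Q_{j+1}$ where $\Theta^{j+1}_n>\alpha_{j+1}-\zeta$. There we have
\[
\alpha_j-2\zeta<\Theta_n^{j+1}\le\Theta^j_n\le\alpha_j+\zeta.
\]
Thus the conclusions of $(\mathrm H_j)$ hold at this point, and $t_{j+1}(|F_n-L_{j+1}|^2+Z_n^{j+1})<3\zeta$. This proves $(\mathrm H_{j+1})$ with $\eta_{j+1}=\zeta$, and completes the induction.

Let $x$ be the unique point of $\bigcap_jQ_j$. Fix $i\ge1$ and $n\ge\ell_i$, and take $j\ge i$ with $\ell_j\ge n+2$. By $(\mathrm H_j)$, there are $n'>\ell_j$ and a point of $Q_j$ at which $Z^0_{n'}<1$ and $Z^i_{n'}<1$. This point lies in the same cell of $\PP_{n+2}$ as $x$. Consequently
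\[
Z_n^0(x)<1,\qquad|F_n(x)-L_i|\le s_i,\qquad x\notin B^i_n.
\]
The first condition, for all $n$, shows that $x\in E$. The second shows that $F_n(x)$ converges to a matrix $L$, with $|F_n(x)-L|\le2s_i$ for $n\ge\ell_i$. The third then gives $\dev(f,L;x,r)\le3\cdot2^{-i}$ for all $r\le\rho_{\ell_i}$. Hence $f$ is differentiable at $x$, the derivative being unique by the choice of $K$.
\end{proof}

\section{Narrowness in charts of higher dimension}\label{sec:high}

\begin{proof}[Proof of Proposition~\ref{prp:high}]
Fix $\Lambda$, $Q$ and $\eps$. As $m<k$, there is a unit vector $a\in\R^k$ orthogonal to all rows of $\Lambda$. Let $\psi=\sk a\phi$, and write $D_vg=\sk{Dg}v$ for real-valued $g$. Then $D_a\psi=1$, and $D_v\psi=0$ for every row $v$ of $\Lambda$. We show that if $M$ is a large integer and $r$ is small, then one of the functions
\[
\sigma_l=\sin(lM\psi/r),\qquad l=1,\dots,M,
\]
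restricted to $Q$, has the required properties. Constants $C$ will be independent of $M$ and $r$, and $o(1)$ refers to $r\to0$ with $M$ fixed. By (F1), for each $v\in\R^k$ and each constant $C(M)$,
\begin{equation}\label{eq:small}
\int_QD_vg\,d\mu=o(1)\quad\text{uniformly over $g$ with }\Lip(g)\le C(M),\ |g|\le C(M)r.
\end{equation}

Let $\{\theta_i\}$ be the partition of unity of (F3) at scale $r$, and let $1\le b\le2M^2$. For $\chi=\sum_i\pm\theta_i$, the function $g=\frac rb\chi\sin(b\psi/r)$ satisfies $|D_ag-\chi\cos(b\psi/r)|\le C/b$ on $K$. Choosing the signs suitably, we get from~\eqref{eq:small} that
\begin{equation}\label{eq:osc}
\sum_i\Bigl|\int_Q\theta_i\cos(b\psi/r)\,d\mu\Bigr|\le\frac Cb+o(1).
\end{equation}
The same holds with $\sin$ in place of $\cos$. For large $M$ and small $r$, every $\sigma_l\one_Q$ therefore satisfies the first two conditions of Definition~\ref{def:narrow}.

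Let $v$ be a row of $\Lambda$ and let $h\colon X\to\R$ be $1$-Lipschitz. The function $h_r=\sum_jh(x_j)\theta_j$ has $\Lip(h_r)\le C$ and $|h-h_r|\le2r$. Since $D_v\sigma_l=0$, applying~\eqref{eq:small} to $\sigma_l(h-h_r)$ gives $\int_Q\sigma_lD_v(h-h_r)\,d\mu=o(1)$, uniformly in $h$. Moreover,
\[
D_vh_r=\sum_{i\sim j}(h(x_j)-h(x_i))\,\theta_iD_v\theta_j,
\]
where $i\sim j$ means that the supports of $\theta_i$ and $\theta_j$ meet. Hence
\[
\Bigl|\int_Q\sigma_lD_vh\,d\mu\Bigr|\le4T_l^v+o(1),\qquad T_l^v=\sum_{i\sim j}\Bigl|\int_Q\sigma_l\theta_i\,rD_v\theta_j\,d\mu\Bigr|.
\]
The number $T_l^v$ does not depend on $h$. Remove the absolute values in its definition by means of signs depending on $i,j,l$, and use $|rD_v\theta_j|\le C$ and the Cauchy--Schwarz inequality. This yields
\[
\frac1M\sum_{l}T_l^v\le C\sum_{i\sim j}\int_Q\theta_i\Bigl|\frac1M\sum_l\pm\sigma_l\Bigr|\,d\mu
\le C\Bigl(\frac1{M^2}\sum_{l,l'}\sum_i\Bigl|\int_Q\theta_i\sigma_l\sigma_{l'}\,d\mu\Bigr|\Bigr)^{1/2}.
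\]
For $l\ne l'$, the sum over $i$ is at most $C/M+o(1)$ by~\eqref{eq:osc}. For $l=l'$ it is at most $1$. So the right-hand side is at most $CM^{-1/2}+o(1)$. Summing over the rows $v$, we find one $l$ such that
\[
\Bigl|\int_Q\sigma_l\sk{Df}\Lambda\,d\mu\Bigr|\le CM^{-1/2}+o(1)
\]
for all $1$-Lipschitz $f\colon X\to\R^m$.
\end{proof}

\section{Detection of curves in charts of dimension one}\label{sec:curve}

We turn to Theorem~\ref{thm:curve}. Throughout this section we assume that $k=1$ and that $K$ is purely $\mu$-unrectifiable but fails to be $m$-narrow for some $m$, and we seek a contradiction. The first step is to show that every bounded function has an approximate primitive, in the spirit of Alberti's Lusin theorem for gradients~\cite{A}.

\begin{lemma}\label{lem:lusin}
There are a Borel set $S\subseteq K$ of positive measure and $C>0$ with the following property. For every bounded Borel function $\omega$ on $S$ and every $\eta>0$ there is $u\colon X\to\R$ with
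\[
\Lip(u)\le1/\eta\qquad\text{and}\qquad\int_S|Du-\omega|\,d\mu\le C\eta\int_S\omega^2\,d\mu.
\]
\end{lemma}

\begin{proof}
Let $\|w\|_*=\sup\{\int wDh\,d\mu\colon\Lip(h)\le1\}$, a continuous seminorm on $L^2(K)$. As $D\phi=1$, we have $|\int w\,d\mu|\le\|w\|_*$. The failure of narrowness therefore provides $Q$ and $\eps>0$ such that no $\sigma$ with $|\sigma|\le\one_Q$ satisfies both $\|\sigma\|_2^2\ge\mu(Q)/4$ and $\|\sigma\|_*\le2\eps$.

Stegall's variational principle~\cite{St} says that a bounded continuous function on a closed, bounded, convex subset of a Hilbert space attains its maximum after an arbitrarily small linear perturbation. So there is $\xi$ with $\|\xi\|_2\le1$ such that
\[
\sigma\mapsto\|\sigma\|_2^2-\|\sigma\|_*/\eps+\sk\sigma\xi
\]
attains its maximum over $\{|\sigma|\le\one_Q\}$ at some $\sigma$. Comparison with $0$ gives $\|\sigma\|_*\le2\eps$. Hence $S=Q\cap\{|\sigma|\le1/2\}$ has positive measure. If $|w|\le\one_S$, comparing the maximum with the average of the values at $\sigma\pm w/2$ gives $\|w\|_*\ge\frac\eps2\|w\|_2^2$.

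By the Hahn--Banach theorem, the distance in $L^1(S)$ from $\omega$ to the convex set $\{Du\colon\Lip(u)\le1/\eta\}$ equals
\[
\sup_{|w|\le\one_S}\Bigl(\int w\omega\,d\mu-\frac{\|w\|_*}\eta\Bigr)\le\sup_{t\ge0}\Bigl(t\|\omega\|_2-\frac{\eps t^2}{2\eta}\Bigr)=\frac{\eta\|\omega\|_2^2}{2\eps}.
\]
Thus $C=1/\eps$ will do.
\end{proof}

The conclusion of Lemma~\ref{lem:lusin} passes to subsets of $S$. We regard $X$ as a subset of $\ell^\infty$, and extend Lipschitz functions to $\ell^\infty$ without increasing their Lipschitz constants or supremum norms. The Lebesgue measure of $J\subseteq\R$ is denoted by $|J|$.

\begin{lemma}\label{lem:curves}
After replacing $S$ by a subset of positive measure, we can find $L\ge1$ and a $\sigma$-finite measure $\pi$ on a measurable family of $L$-Lipschitz curves $\gamma\colon\R\to\ell^\infty$, each equipped with a set $J_\gamma\subseteq\R$, such that $\gamma(t)\in S$ and $\phi(\gamma(t))=t$ for all $t\in J_\gamma$, and
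\begin{equation}\label{eq:rep}
\mu(A)=\int|J_\gamma\cap\gamma^{-1}(A)|\,d\pi(\gamma)\qquad\text{for Borel }A\subseteq S.
\end{equation}
\end{lemma}

\begin{proof}
By (F2) we may assume that $\mu|_S=\int\mu_\gamma\,d\mathbb P(\gamma)$. Given an integer $L$ and a closed rational interval of length less than $1/L$, restrict each $\gamma$ to the compact set of those $t$ in the interval for which
\[
d(\gamma(s),\gamma(t))\le L|\phi(\gamma(s))-\phi(\gamma(t))|\quad\text{whenever }|s-t|<1/L.
\]
These countably many sets cover almost all of the domain of $\gamma$. So for some choice of $L$ and the interval, the restricted curves represent a non-zero measure $\varrho\mu\le\mu|_S$. Replace $S$ by $S\cap\{\varrho>0\}$, and the restricted measures $\mu_\gamma$ by $\varrho^{-1}\mu_\gamma|_S$.

Reparametrise each restricted curve by $\phi$. Extend it affinely across the bounded gaps of its domain and by constants on the unbounded ones. Now $\mu_\gamma$ is the image of a measure $p_\gamma(t)\,dt$, where $p_\gamma(t)$ may be taken jointly measurable and zero unless $t$ lies in the domain of the unextended curve and $\gamma(t)\in S$. For each $a>0$ take a copy of $\gamma$ with $J_\gamma=\{p_\gamma>a\}$, and let $\pi=\mathbb P\otimes da$.
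\end{proof}

If $u$ is Lipschitz, then by~\eqref{eq:rep} we have $(u\circ\gamma)'(t)=Du(\gamma(t))$ for $\pi$-almost every $\gamma$ and almost every $t\in J_\gamma$. We say that $\gamma$ \emph{visits} $A$ if $\gamma(J_\gamma)$ meets $A$.

\paragraph{Rescaling at a regular point.}
For rational $\delta,s>0$, consider the measure obtained from~\eqref{eq:rep} by counting only those $t\in J_\gamma$ for which $|[t-h,t+h]\setminus J_\gamma|>\delta h$ for some $h\le s$. Its density $b_{\delta,s}$ with respect to $\mu$ decreases to zero almost everywhere as $s\downarrow0$, by the Lebesgue density theorem on $\R$. Call $x\in S$ \emph{regular} if it is a density point of $S$ and a Lebesgue point of every $b_{\delta,s}$, and if $b_{\delta,s}(x)\to0$ as $s\downarrow0$ for every $\delta$. Almost every point of $S$ is regular.

Fix a regular $x$, assume without loss of generality that $\phi(x)=0$, and put $R=100L$. For small $r>0$ we divide distances, the function $\phi$ and the time parameter by $r$. We also normalise $\mu$ and $\pi$ so that $\mu(B(x,1))=1$ and~\eqref{eq:rep} remains true. This affects neither $L$ nor Lemma~\ref{lem:lusin}. From now on we work in these units, and $o(1)$ refers to $r\to0$ with all other parameters fixed. Constants $c,C>0$ depend only on $L$, the doubling constant and the constant of Lemma~\ref{lem:lusin}.

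Let $\Gamma$ be the family of curves which visit $B(x,R)$ and satisfy
\begin{equation}\label{eq:gaps}
|[-3R,3R]\setminus J_\gamma|\le\delta(r).
\end{equation}
If $\delta(r)\to0$ sufficiently slowly, then the regularity of $x$ gives
\begin{equation}\label{eq:occ}
\int_\Gamma|J_\gamma\cap\gamma^{-1}(A)|\,d\pi\ge\mu(A)-o(1)\quad\text{uniformly over Borel }A\subseteq B(x,R).
\end{equation}
Let $\Gamma(y,s)$ be the set of curves of $\Gamma$ which visit $B(y,s)$. For fixed $s\in(0,R]$, small $r$ and all $y\in X$ we have
\begin{gather}
\pi\{\gamma\in\Gamma\colon d(\gamma(t),y)\le s\text{ for some }|t|\le R\}\le C\mu(B(y,s))/s,\label{eq:upper}\\
\pi(\Gamma(y,s))\ge\mu(B(y,s))/(4s)\qquad\text{if }B(y,s)\subseteq B(x,R).\label{eq:lower}
\end{gather}
Indeed, by~\eqref{eq:gaps}, a curve counted in~\eqref{eq:upper} lies in $B(y,3Ls)$ for a set of times in $J_\gamma$ of measure at least $s$. For~\eqref{eq:lower}, note that the times in $J_\gamma$ at which a curve lies in $B(y,s)$ belong to $[\phi(y)-s,\phi(y)+s]$, and apply~\eqref{eq:occ}. In particular $\pi(\Gamma)\le C$, so by~\eqref{eq:occ} every interval $I$ satisfies
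\begin{equation}\label{eq:slab}
\mu(B(x,R)\cap\phi^{-1}(I))\le C|I|+o(1).
\end{equation}

The next lemma says that most pairs of curves which are moderately close at three times are extremely close at the middle one. It is essential that $\eps$ does not depend on $\kappa$.

\begin{lemma}\label{lem:pairs}
For every $\beta>0$ there is $\eps>0$ such that the following holds for each $\kappa\in(0,1)$ and all sufficiently small $r$. Let $|t_0|\le1$, and let $\Pi$ be a measure on $\Gamma(x,2)^2$ with both marginals at most $\pi$. If $\Pi$-almost every pair $(\gamma,\tilde\gamma)$ satisfies
\[
d(\gamma(t),\tilde\gamma(t))\le\eps\quad\text{for }t\in\{t_0-1,t_0,t_0+1\},\qquad d(\gamma(t_0),\tilde\gamma(t_0))\ge\kappa,
\]
then the total mass $\|\Pi\|$ is less than $\beta$.
\end{lemma}

\begin{proof}
For $|t|\le2$, the curves of $\Gamma(x,2)$ stay within distance $R/10$ of $x$ and within $o(1)$ of $X$. Take the partition of unity of (F3) at scale $\kappa/10$, and let $g=\sum_i\pm\theta_i$ with independent random signs. If $y,z\in X$ and $d(y,z)\ge\kappa/2$, then some $\theta_i$ is at least $c$ at $y$ and vanishes at $z$. So the expectation of $|g(y)-g(z)|$ is at least $c$. We may therefore fix $g$ with $|g|\le1$, $\Lip(g)\le C/\kappa$ and
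\begin{equation}\label{eq:sep}
\int|g(\gamma(t_0))-g(\tilde\gamma(t_0))|\,d\Pi\ge c\|\Pi\|.
\end{equation}

Let $\eta\in(0,1)$, $\Delta=\eta\kappa$ and $I=[t_0,t_0+\Delta]$. Apply Lemma~\ref{lem:lusin} to $\omega=g\one_{B(x,R)\cap\phi^{-1}(I)}$. By~\eqref{eq:slab}, the resulting function $u$ satisfies $\int_S|Du-\omega|\,d\mu\le C\eta\Delta$. Put $v=u/\Delta$. Now apply Lemma~\ref{lem:lusin} again, to the real and imaginary parts of $e^{\mathrm iv}\one_{B(x,R)}$. We obtain a complex-valued function $\tilde u$ with $\Lip(\tilde u)\le2/\eta$ and $\int_{S\cap B(x,R)}|D\tilde u-e^{\mathrm iv}|\,d\mu\le C\eta$. Define
\[
\mathcal E(\gamma)=\eta+\int_{t_0-1}^{t_0+1}\Bigl(\bigl|(v\circ\gamma)'-\Delta^{-1}\one_I\,g\circ\gamma\bigr|+\bigl|(\tilde u\circ\gamma)'-e^{\mathrm iv\circ\gamma}\bigr|\Bigr)\,dt.
\]
Using~\eqref{eq:rep} for the times in $J_\gamma$ and~\eqref{eq:gaps} for the other times, we get
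\[
\int_{\Gamma(x,2)}\mathcal E\,d\pi\le C\eta+o(1).
\]

The function $g\circ\gamma$ varies by at most $C\eta$ on $I$. Hence, up to an error $C\mathcal E(\gamma)$, the function $v\circ\gamma$ equals $v(\gamma(t_0))$ on $[t_0-1,t_0]$ and equals $v(\gamma(t_0))+g(\gamma(t_0))$ on $[t_0+\Delta,t_0+1]$. Integrating $(\tilde u\circ\gamma)'$, we find
\begin{align*}
\tilde u(\gamma(t_0))-\tilde u(\gamma(t_0-1))&=e^{\mathrm iv(\gamma(t_0))}+O(\mathcal E(\gamma)),\\
\tilde u(\gamma(t_0+1))-\tilde u(\gamma(t_0))&=e^{\mathrm iv(\gamma(t_0))}e^{\mathrm ig(\gamma(t_0))}+O(\mathcal E(\gamma)).
\end{align*}
For $\Pi$-almost every pair, the left-hand sides for $\gamma$ and $\tilde\gamma$ differ by at most $4\eps/\eta$. Since $|g|\le1$, it follows that
\[
|g(\gamma(t_0))-g(\tilde\gamma(t_0))|\le C\bigl|e^{\mathrm ig(\gamma(t_0))}-e^{\mathrm ig(\tilde\gamma(t_0))}\bigr|\le C\bigl(\eps/\eta+\mathcal E(\gamma)+\mathcal E(\tilde\gamma)\bigr).
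\]
By~\eqref{eq:sep}, $\|\Pi\|\le C(\eps/\eta+\eta)+o(1)$. Take $\eps=\eta^2$, with $\eta$ small in terms of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
We construct a measure $\Pi$ which contradicts Lemma~\ref{lem:pairs}. The scale-invariant quantity
\[
\vartheta(y,s)=\frac1s\sup\{d(p,q)-L|\phi(p)-\phi(q)|\colon p,q\in B(y,s)\}
\]
measures how far $B(y,s)$ is from being a single curve. Suppose that $\vartheta(y,s)\le1/4$ for all $s\le s_0$ and all $y$ in a set of positive measure. Taking $s=2d(p,q)$, we get $d(p,q)\le2L|\phi(p)-\phi(q)|$ for nearby points $p,q$ of that set, which therefore contains a curve fragment of positive measure. As $K$ is purely $\mu$-unrectifiable, we conclude that
\begin{equation}\label{eq:limsup}
\limsup_{s\to0}\vartheta(y,s)\ge1/4\quad\text{for almost every }y\in S.
\end{equation}

We shall use the following consequence of the triangle inequality. Suppose that $d(p,q)-L|\phi(p)-\phi(q)|\ge20Ls$, that $\gamma\in\Gamma(p,s)$ and $\tilde\gamma\in\Gamma(q,s)$, and that $|t-\phi(p)|\le s$. Then
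\begin{equation}\label{eq:apart}
\begin{gathered}
d(\gamma(t),p)\le3Ls,\qquad d(\tilde\gamma(t),q)\le3Ls+L|\phi(p)-\phi(q)|,\\
d(\gamma(t),\tilde\gamma(t))\ge10Ls.
\end{gathered}
\end{equation}

\emph{Case 1: some regular point $x$ satisfying~\eqref{eq:limsup} has $\liminf_{s\to0}\vartheta(x,s)=0$.}
Let $0<a<1/(4R)$, and take an arbitrarily small $s_0$ with $\vartheta(x,s_0)\le a$. Since $s\vartheta(x,s)$ is non-decreasing in $s$, by~\eqref{eq:limsup} there is a first $n\ge1$ with $\vartheta(x,R^{-n}s_0)>a$. We rescale by $r=R^{-n}s_0$, so that
\[
\vartheta(x,1)>a\ge\vartheta(x,R).
\]
Choose $p,q\in B(x,1)$ with $d(p,q)-L|\phi(p)-\phi(q)|>a$, and put $s=a/(20L)$.

By $\vartheta(x,R)\le a$ and~\eqref{eq:gaps}, any two curves of $\Gamma(x,2)$ are within $2aR$ of each other at all times $|t|\le2$. For the same reason, each of them is within $2aR$ of $p$ at time $\phi(p)$. Hence~\eqref{eq:lower}, \eqref{eq:upper} and doubling give
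\[
\frac14\le\pi(\Gamma(x,1))\le\frac{C\mu(B(p,2aR))}{2aR}\le\frac{C\mu(B(p,s))}s\le C\pi(\Gamma(p,s)).
\]
The same holds for $q$. So $\Gamma(p,s)$ and $\Gamma(q,s)$ both have measure at least some $\beta>0$ which does not depend on $a$. Let $\Pi$ be the product of the restrictions of $\pi$ to these two families, divided by the larger of their measures. Its marginals are at most $\pi$, and $\|\Pi\|\ge\beta$. Take $\eps$ from Lemma~\ref{lem:pairs} for this $\beta$, and choose $a$ so that $2aR\le\eps$. In view of~\eqref{eq:apart}, $\Pi$ contradicts the lemma with $t_0=\phi(p)$ and $\kappa=a/2$.

\emph{Case 2: $\liminf_{s\to0}\vartheta(y,s)>0$ for almost every $y\in S$.}
There are then $a\in(0,1)$, $s_0>0$ and a set $S_0\subseteq S$ of positive measure such that $\vartheta(y,s)>a$ for all $y\in S_0$ and $s\le s_0$. We rescale at a regular point $x$ which is a density point of $S_0$. By doubling, every point of $B(x,R)$ is within $o(1)$ of $S_0$. Let $\mathfrak m$ be the measure $\pi\otimes\pi\otimes dt$ on $\Gamma^2\times[-R,R]$, which has mass at most $C$. For fixed $s\in(0,1)$ put
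\[
P(s)=\mathfrak m\{(\gamma,\tilde\gamma,t)\in\Gamma(x,1)^2\times[-1,1]\colon d(\gamma(t),\tilde\gamma(t))\le s\}.
\]
Let $\{y_i\}$ be a maximal $s$-separated subset of $S_0\cap B(x,R/2)$. For each triple counted in $P(s)$ there is $i$ such that $\gamma(t)$ and $\tilde\gamma(t)$ are within $3s$ of $y_i$, and $|t-\phi(y_i)|\le3s$. By~\eqref{eq:upper},
\[
P(s)\le C\sum_i\mu(B(y_i,s))^2/s.
\]
On the other hand, choose $p_i,q_i\in B(y_i,s)$ witnessing $\vartheta(y_i,s)>a$, and let $s'=as/(20L)$. By~\eqref{eq:lower}, the set
\[
\Gamma(p_i,s')\times\Gamma(q_i,s')\times[\phi(p_i)-s',\phi(p_i)+s']
\]
has $\mathfrak m$-measure at least $c(a)\mu(B(y_i,s))^2/s$. By~\eqref{eq:apart}, on this set $d(\gamma(t),y_i)\le2s$ and $as/2\le d(\gamma(t),\tilde\gamma(t))\le5Ls$. The first of these inequalities shows that the sets have bounded overlap. Therefore
\[
P(s)\le C(a)\,\mathfrak m\{as/2\le d(\gamma(t),\tilde\gamma(t))\le5Ls\}.
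\]
Apply this to $n$ values of $s$ for which the intervals $[as/2,5Ls]$ are disjoint, and let $\kappa$ be the smallest of them. As $P$ is non-decreasing, $P(\kappa)\le C(a)/n$ for small $r$. So for some $t_0\in[-1,1]$,
\begin{equation}\label{eq:collide}
(\pi\otimes\pi)\{(\gamma,\tilde\gamma)\in\Gamma(x,1)^2\colon d(\gamma(t_0),\tilde\gamma(t_0))\le\kappa\}\le C(a)/n.
\end{equation}

Take $\eps$ from Lemma~\ref{lem:pairs} for $\beta=1/16$. By doubling, $\Gamma(x,1)$ can be split into at most $N=N(\eps)$ classes, such that curves in the same class are within $\eps$ of each other at times $t_0-1$, $t_0$ and $t_0+1$. Since $\pi(\Gamma(x,1))\ge1/4$, the classes $G$ with $\pi(G)\ge1/(8N)$ have total measure at least $1/8$. The sum over these classes of $\pi|_G\otimes\pi|_G/\pi(G)$ has marginals at most $\pi$ and mass at least $1/8$. By~\eqref{eq:collide}, deleting the pairs with $d(\gamma(t_0),\tilde\gamma(t_0))\le\kappa$ removes mass at most $8NC(a)/n$. If $n$ was chosen large, the remaining measure $\Pi$ has mass at least $1/16$, which again contradicts Lemma~\ref{lem:pairs}.
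\end{proof}

\section{Non-differentiability in rectifiable spaces}\label{sec:rect}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
By (F2), $\mu$ vanishes on $\mathcal H^1$-null sets. Up to such a set, every curve fragment is a countable union of bilipschitz images of compact subsets of $\R$, see~\cite{Ki}. We can thus cover almost all of $X$ by disjoint compact sets $K_i$ with the following properties: $K_i$ lies in one chart of the atlas, whose map we denote by $\phi_i$; there is a bilipschitz embedding $\psi_i\colon K_i\to\R$; and $\mu$ and $\mathcal H^1$ have the same null subsets in $K_i$.

As $X$ is doubling, each $X\setminus K_i$ carries a locally finite Lipschitz partition of unity $\{\theta_{i,l}\}_l$ of Whitney type, with associated points $x_{i,l}\in K_i$. Every Lipschitz function $g$ on $K_i$ is extended to a Lipschitz function on $X$ by the formula $\sum_lg(x_{i,l})\theta_{i,l}$. Let $X_0$ be the set of $x\in\bigcup_iK_i$ such that all $\theta_{i,l}$ are differentiable at $x$ and, for the index $i$ with $x\in K_i$, the point $\psi_i(x)$ is a density point of $\psi_i(K_i)$ at which $\phi_i\circ\psi_i^{-1}$ is differentiable. Then $X_0$ has full measure.

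Let $N\subseteq X_0$ be null. Each set $\psi_i(N\cap K_i)$ is Lebesgue null, so by~\cite{Z} there is a Lipschitz function $g_i\colon\R\to\R$ differentiable at none of its points. Let $f_i$ be the above extension of $g_i\circ\psi_i$. It is differentiable on $X_0\setminus K_i$. If it were differentiable at some $x\in N\cap K_i$, then $g_i$ would be differentiable at $\psi_i(x)$ relative to $\psi_i(K_i)$. For a Lipschitz function at a density point this implies ordinary differentiability, contrary to the choice of $g_i$.

Choose $c_i>0$ with $\sum_ic_i(\|f_i\|_\infty+\Lip(f_i))<\infty$, and put $f=\sum_ic_if_i$. At a point of $N\cap K_i$, the function $f-c_if_i$ is differentiable, being a limit in the Lipschitz norm of functions differentiable there. Since $f_i$ is not differentiable at this point, neither is $f$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} G. Alberti. A Lusin type theorem for gradients. \emph{J. Funct. Anal.} 100 (1991).
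\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss. Differentiability of Lipschitz functions, structure of null sets, and other problems. \emph{Proceedings of the International Congress of Mathematicians 2010}, vol.~III.
\bibitem{B} D. Bate. Structure of measures in Lipschitz differentiability spaces. \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{BP} J. M. Borwein and D. Preiss. A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions. \emph{Trans. Amer. Math. Soc.} 303 (1987).
\bibitem{Ch} J. Cheeger. Differentiability of Lipschitz functions on metric measure spaces. \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{DoM} M. Dor\'e and O. Maleva. A compact null set containing a differentiability point of every Lipschitz function. \emph{Math. Ann.} 351 (2011).
\bibitem{DM16} M. Dymond and O. Maleva. Differentiability inside sets with Minkowski dimension one. \emph{Michigan Math. J.} 65 (2016).
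\bibitem{DM} M. Dymond and O. Maleva. A dichotomy of sets via typical differentiability. \emph{Forum Math. Sigma} 8 (2020); arXiv:1909.03487.
\bibitem{EPS} S. Eriksson-Bique, A. Pinamonti and G. Speight. Universal differentiability sets in Laakso space. \emph{Nonlinear Anal.} (2025).
\bibitem{Ka} S. Kakutani. On equivalence of infinite product measures. \emph{Ann. of Math.} 49 (1948).
\bibitem{Ki} B. Kirchheim. Rectifiable metric spaces: local structure and regularity of the Hausdorff measure. \emph{Proc. Amer. Math. Soc.} 121 (1994).
\bibitem{LPS} E. Le Donne, A. Pinamonti and G. Speight. Universal differentiability sets and maximal directional derivatives in Carnot groups. \emph{J. Math. Pures Appl.} 121 (2019).
\bibitem{LPT} J. Lindenstrauss, D. Preiss and J. Ti\v ser. \emph{Fr\'echet Differentiability of Lipschitz Functions and Porous Sets in Banach Spaces}. Princeton University Press, 2012.
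\bibitem{PS1} A. Pinamonti and G. Speight. A measure zero universal differentiability set in the Heisenberg group. \emph{Math. Ann.} 368 (2017).
\bibitem{PS2} A. Pinamonti and G. Speight. Universal differentiability sets in Carnot groups of arbitrarily high step. \emph{Israel J. Math.} 240 (2020).
\bibitem{PR} M. Popov and B. Randrianantoanina. \emph{Narrow Operators on Function Spaces and Vector Lattices}. De Gruyter, 2013.
\bibitem{P} D. Preiss. Differentiability of Lipschitz functions on Banach spaces. \emph{J. Funct. Anal.} 91 (1990).
\bibitem{PSp} D. Preiss and G. Speight. Differentiability of Lipschitz functions in Lebesgue null sets. \emph{Invent. Math.} 199 (2015).
\bibitem{S} A. Schioppa. Poincar\'e inequalities for mutually singular measures. \emph{Anal. Geom. Metr. Spaces} 3 (2015).
\bibitem{St} C. Stegall. Optimization of functions on certain subsets of Banach spaces. \emph{Math. Ann.} 236 (1978).
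\bibitem{Z} Z. Zahorski. Sur l'ensemble des points de non-d\'erivabilit\'e d'une fonction continue. \emph{Bull. Soc. Math. France} 74 (1946).
\end{thebibliography}
\end{document}
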